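# Geometric averages of strings and the hardness of multiple alignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that multiple sequence alignment with the sum-of-pairs score and the median string problem have no polynomial-time approximation scheme, unless every problem in NP can be solved in quasi-polynomial time. This holds for binary strings with unit costs, and for every other fixed metric scoring scheme. When the scoring scheme is part of the input, we rule out every approximation ratio below 2, so the ratio of the classical center-star algorithm is optimal. Our method treats an alignment as a joint registration to a barycenter in a quotient space. When the quotient construction is iterated, finding a barycenter becomes an interactive game, and we show both that this game can verify NP statements and that strings can simulate it.

## 1. Introduction

Multiple sequence alignment is a basic task in computational biology. It asks us to write a collection of strings in the rows of an array, with gaps inserted, so that the letters in each column are as similar as possible. Two objectives are standard. The *sum-of-pairs* objective adds the costs of all pairs of rows. The *median string* objective, also called star alignment, adds the edit distances from the input strings to a freely chosen consensus string. Both can be approximated within a factor of 2 when the costs form a metric [12]. Whether they admit a polynomial-time approximation scheme, or even a constant ratio below 2, has been open since the 1990s; see [13, 16, 9]. This paper answers the first question negatively for every fixed metric, and the second negatively when the metric is part of the input.

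Our construction resembles the method of Needham and Weighill [18] for registering partitioned datasets. They regard a dataset as a point in a quotient by a group of relabelings, and they label an ensemble by matching each member to a barycenter. Finding such a barycenter splits into choosing a relabeling of each member and then finding a barycenter in each coordinate. In their main application the coordinates again lie in a quotient, so this splitting is used twice. In our setting a similar splitting occurs polylogarithmically many times. The result alternates between two steps: every member of the ensemble makes a choice, and then a coordinate is drawn at random. These are the moves of an interactive proof. We use this to show that barycenters in certain iterated quotients are hard to approximate (Theorem 11), and then show that binary strings reproduce these barycenter problems up to a small error (Proposition 12).

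We obtain two results on alignment, both assuming that NP does not have quasi-polynomial-time algorithms. For every fixed metric scoring scheme, neither objective can be approximated within a factor of 1.001 in quasi-polynomial time (Theorem 13). If the scoring scheme is part of the input, the same is true for every factor $2-\varepsilon$, even when all nonzero costs are 1 or 2 (Theorem 14). Our reductions take quasi-polynomial time, so they do not prove NP-hardness. We also do not determine the best ratio for a fixed scheme.

The paper is organized as follows. Section 2 defines the alignment problems and the quotient spaces that we use. Section 3 proves that barycenters in these spaces are hard to approximate. Section 4 applies this to strings. We first review related work.

**Multiple alignment.** For $M$ strings, Gusfield's center-star algorithm has ratio $2-2/M$ [12]. For the sum-of-pairs objective this was improved to $2-3/M$ by Pevzner [20], and to $2-l/M$ for any fixed $l$ by Bafna, Lawler and Pevzner [4]. Approximation schemes exist for alignments confined to a band of constant width [16], and the factor 2 has been beaten for medians of permutations [9]. Exact optimization is NP-hard [23, 8, 14, 19], and Elias proved this for every metric on two or more letters [11]. Hardness of approximation was known for some non-metric schemes [23, 14], and for a variant in which pairs of rows carry weights [17]. To our knowledge, no constant factor was previously excluded for either objective with metric costs.

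**Interactive proofs.** The game in Section 3.1 adapts the folding technique of interactive proofs of proximity [22, 5], in a multilinear form close to [24]. Lemma 9 is a version of the proximity lemmas in [7, 6]. The quadratic test in Section 3.2 comes from the Hadamard PCP [3]. Games in which the provers receive independent questions were studied in [1]. What is needed here is a protocol in which no coin depends on a player's identity and success is measured only by agreement among players.

**Geometry of edit distance.** Khot and Naor studied both edit distance and quotients of the cube by codes in their work on nonembeddability [15]. Shifts at many nested scales appear in the query lower bounds of Andoni, Krauthgamer and Onak [2]. Interactive proofs were used in [10] to prove hardness of finding a pair of strings with a long common subsequence. Our simulation is in the spirit of these constructions, but it must control all rows of an alignment at once, as well as an arbitrary consensus string.

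## 2. Alignments and tree quotients

In this section, we define our two objectives and the quotient spaces that model them. All probabilities and expectations over finite sets are uniform.

### 2.1. Alignments

**Definition 1.** A *scoring scheme* on a finite alphabet $\Sigma$ is a metric $d$ on $\Sigma\cup\{-\}$, where $-$ is the gap symbol. An *alignment* $A$ of strings $x_1,\dots,x_M$ is an array over $\Sigma\cup\{-\}$ whose $j$th row spells $x_j$ once gaps are deleted. We write $d_A(i,j)$ for the sum over columns of the distance between the entries in rows $i$ and $j$. The edit distance $\mathrm{ED}$ of two strings is the least cost of an alignment of them. Set

$$\mathrm{SP}=\min_A\ \mathbb E_{i,j}\,d_A(i,j),\qquad \mathrm{Med}=\min_{y\in\Sigma^*}\ \mathbb E_j\,\mathrm{ED}(x_j,y).$$

These differ from the usual objectives only by normalization. *Unit costs* means that all distinct symbols are at distance 1.

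We will use a standard observation. Optimal alignments of $x_1,\dots,x_M$ to a string $y$ can be merged into one alignment $A$, with $y$ as an extra row, such that $d_A(j,y)=\mathrm{ED}(x_j,y)$ for every $j$. To do so, give each letter that is not aligned with a letter of $y$ its own column.

*Quasi-polynomial* means $\exp((\log N)^{O(1)})$, where $N$ is the input length. We call a problem *quasi-NP-hard* if a quasi-polynomial-time algorithm for it would give one for every language in NP.

### 2.2. Tree quotients

**Definition 2.** A *tree of depth $H$* is a product $\mathcal B=B_1\times\dots\times B_H$ of nonempty finite ordered sets. Its elements are *leaves*, and their coordinates are *coins*. A *strategy* is a map $a:\mathcal B\to\mathbb F_2^H$ such that $a_i(b)$ depends only on $b_1,\dots,b_{i-1}$.

Strategies form a group under addition. Since some $B_i$ may be singletons, we can also describe a tree by *rounds*. In each round a message of several bits is chosen, and then a coin is drawn.

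**Definition 3.** An *ensemble* on $\mathcal B$ consists of a map $S:\mathcal B\to\mathbb F_2^H$ and functions $\phi_1,\dots,\phi_M:\mathcal B\to\mathbb F_2$, called its *members*. A *registration* is a choice of strategies $a^1,\dots,a^M$. Its *signs* and its *mean* are

$$X_j(b)=(-1)^{\phi_j(b)+S(b)\cdot a^j(b)},\qquad \beta(b)=\mathbb E_j\,X_j(b).$$

For $p\in\{1,2\}$, let $V_p$ be the maximum of $\mathbb E_b|\beta(b)|^p$ over all registrations.

A strategy $a$ acts on $[-1,1]^{\mathcal B}$ by multiplication by $(-1)^{S\cdot a}$. We call the orbit space a *tree quotient*, and we give it the quotient $d_p$ of the normalized $\ell^p$ metric. The next statement is the global counterpart, for these spaces, of the description of barycenters in [18].

**Proposition 4.** *For $p\in\{1,2\}$,*

$$\min_{g}\ \mathbb E_j\,d_p\big([g],[(-1)^{\phi_j}]\big)^p=1-V_p .$$

*Proof.* The left side is the minimum of $\mathbb E_b\mathbb E_j|g(b)-X_j(b)|^p$ over both $g$ and the registration. Once the registration is fixed, we can minimize separately at each leaf. The median of the signs gives $1-|\beta(b)|$ for $p=1$, and their mean gives $1-\beta(b)^2$ for $p=2$. ∎

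**Example 5.** Let $H=1$ and $S\equiv1$. The orbit of a member $\phi$ is $\{\phi,\phi+1\}$, which is a partition of $\mathcal B$ into two unlabeled blocks. A registration labels the blocks of every member. In a deeper tree, further relabelings may be chosen independently inside each subtree.

### 2.3. Order-preserving maps

An alignment must preserve order, so we need to realize strategies by increasing maps. Fix an integer $R\ge2$ and let

$$T=\prod_{i=1}^H\big(\{0,\dots,R-1\}^2\times B_i\big),\qquad n=|T|=R^{2H}|\mathcal B|,$$

with the lexicographic order. For $t=(s_1,f_1,b_1,\dots,s_H,f_H,b_H)\in T$, write

$$b(t)=(b_i)_i,\qquad r(t)=(s_i,f_i)_i,\qquad \rho(t)=(s_i \bmod 2)_i\in\mathbb F_2^H .$$

We identify $t$ with the pair $(r(t),b(t))$. Let $T^\circ$ consist of those $t$ with every $s_i\le R-2$. It omits at most $Hn/R$ elements, and every leaf occurs in it equally often.

**Lemma 6.**

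1. *For every strategy $a$ there is a strictly increasing map $\pi_a:T^\circ\to T$ with $b(\pi_at)=b(t)$ and $\rho(\pi_at)=\rho(t)+a(b(t))$.*
2. *Let $\pi$ be an increasing map from a subset of $T$ to $T$. There are strategies $a^r$, one for each $r$, such that $\rho(\pi(r,b))=a^r(b)$ for all but at most $Hn/R$ points $(r,b)$ in the domain of $\pi$.*

*Proof.* For point 1, replace each $s_i$ by $s_i+a_i(b(t))$, reading $a_i$ as an integer in $\{0,1\}$. Suppose that $t<t'$ first differ in their $i$th triples. They share $b_1,\dots,b_{i-1}$, so they receive the same shifts $a_1,\dots,a_i$. Hence their order is preserved.

For point 2, fix $i$. A *frame* is a subset of $T$ obtained by prescribing all digits up to and including $s_i$. A *window* is obtained by also prescribing $f_i$. Frames and windows are intervals, and each frame consists of $R$ windows of equal size.

Call a window *split* if its image under $\pi$ meets more than one frame. Since $\pi$ is increasing, the last frames met by distinct split windows are distinct. Thus at most a $1/R$ fraction of the windows are split. On every other window $\rho_i\circ\pi$ is constant.

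The window containing $(r,b)$ is determined by $r$ and $b_1,\dots,b_{i-1}$. Define $a_i^r(b)$ to be this constant, or 0 if the window is split or misses the domain. Then $a^r$ is a strategy. The required identity holds outside the split windows, and summing over $i$ gives the bound. ∎

We call the points excluded in point 2 *exceptional* for $\pi$.

## 3. Barycenters in tree quotients

This section proves that $V_1$ and $V_2$ are hard to approximate. We first construct a game in which many players try to agree, and then convert it into an ensemble.

### 3.1. Agreement games

**Definition 7.** A *game* consists of a set $J$ of players, a tree $Z$ with $h$ rounds of $k$ bits each, and an output

$$\mathrm{out}(j,z,m)\in\mathbb F_2^k\cup\{\bot\}$$

for each player $j$, leaf $z$ and message sequence $m\in(\mathbb F_2^k)^h$. Its *value* is the maximum, over all choices of a strategy $m^j$ for each player, of

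$$\mathbb E_z\ \max_{c\ne\bot}\ \Pr_j\big[\mathrm{out}(j,z,m^j(z))=c\big].$$

We use the following consequence of the PCP theorem and parallel repetition.

**Theorem 8** ([3, 21]). *For every $\delta>0$ there is a finite set $\mathcal A$ for which the following is NP-hard. Given variables with values in $\mathcal A$ and a list of constraints $e=(u,u',P_e)$, each requiring the values of $u$ and $u'$ to form a pair in $P_e\subseteq\mathcal A^2$, distinguish the case where some assignment satisfies all constraints from the case where no assignment satisfies more than a $\delta$ fraction.*

We also need a lemma on random linear combinations.

**Lemma 9.** *Let $0<\eta\le1$. Let $C$ be an $\mathbb F_q$-linear space of functions $J\to\mathbb F_q^3$, any two of which agree on at most an $\eta^3/2$ fraction of $J$. Let $U\subseteq J$, let $w^0,w^1:J\to\mathbb F_q^3$, and suppose that*

$$\Pr_j\big[j\in U,\ w^0(j)=c^0(j),\ w^1(j)=c^1(j)\big]\le\alpha\qquad\text{for all }c^0,c^1\in C .$$

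*Then there are at most $4\eta^{-4}$ elements $z\in\mathbb F_q$ for which some $c_z\in C$ agrees with $w^0+zw^1$ on a subset $U_z\subseteq U$ of size at least $(\alpha+\eta)|J|$.*

*Proof.* Let $Y$ be the set of such $z$, and assume it is nonempty. For fixed $c^0,c^1\in C$, at most $1/\eta$ elements of $Y$ satisfy $c_z=c^0+zc^1$. Indeed, at a point lying in two of the corresponding sets $U_z$ we have $(w^0,w^1)=(c^0,c^1)$. After deleting all points of $U$ where this equality holds, these sets are disjoint and each has size at least $\eta|J|$.

Draw $z,z',z''$ independently from $Y$. By convexity,

$$\mathbb E\,\frac{|U_z\cap U_{z'}\cap U_{z''}|}{|J|}=\mathbb E_j\Pr_z[j\in U_z]^3\ge\eta^3 .$$

If $z\ne z'$, choose $c^0,c^1\in C$ with $c_z=c^0+zc^1$ and $c_{z'}=c^0+z'c^1$. On the triple intersection, $c_{z''}$ agrees with $c^0+z''c^1$. The intersection therefore has relative size at most $\eta^3/2$ unless these two functions are equal. By the first paragraph, they are equal with probability at most $1/(\eta|Y|)$. Hence

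$$\eta^3\le\frac{\eta^3}{2}+\frac1{|Y|}+\frac1{\eta|Y|},$$

which gives $|Y|\le4\eta^{-4}$. ∎

**Proposition 10.** *Fix $0<\varepsilon<1$ and a language in NP. In quasi-polynomial time, one can map each input to a game whose value is 1 for yes-instances and at most $\varepsilon$ for no-instances. The quantities $h$, $k$, $\log|J|$ and $\log|Z|$ are polylogarithmic, and $2^k\ge1/\varepsilon$. For each $z$, the reduction also provides a Boolean circuit of polylogarithmic size that takes $(j,m,c)$ and decides whether $\mathrm{out}(j,z,m)=c$.*

*Proof.* Apply Theorem 8 with $\delta=\varepsilon^2/32$, and identify the variables with points of $\{0,1\}^D$, where $1\le D=O(\log N)$. Put $\eta=\varepsilon/(4D)$. Let $q$ be the least power of 2 with $q\ge\max\{|\mathcal A|,4\eta^{-5}\}$, and regard $\mathcal A$ as a subset of $\mathbb F_q$. Note that $D/q\le\eta^3/2$.

Let $J=\mathbb F_q^D$ and $k=3\log_2q$, and pad messages and outputs to $k$ bits. Player $j$ proceeds as follows.

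1. The player chooses $g\in\mathbb F_q$. Then a constraint $e=(u,u',P_e)$ is drawn.
2. The player chooses $v,v'\in\mathbb F_q$. Set $w_0=(g,v,v')$. This round has a trivial coin.
3. For $i=1,\dots,D$, the player chooses $\Delta_i\in\mathbb F_q^3$, and then $z_i\in\mathbb F_q$ is drawn. Set
$$w_i=w_{i-1}+z_i\Delta_i-(j_i,u_i,u_i')\odot\Delta_i,$$
where $\odot$ is the coordinatewise product.

The output is $c$ if $(v,v')\in P_e$ and $w_D=(c,c,c)$. Otherwise it is $\bot$. For fixed coins, computing it takes $O(D)$ field operations and one lookup in a table of constant size. This gives the size claims.

For a multilinear polynomial $F\in\mathbb F_q[\mathsf x_1,\dots,\mathsf x_D]$, write $\hat F(j)=(F(j),F(u),F(u'))$. If $F=F^0+\mathsf x_iF^1$, then

$$\hat F=\hat F^0+(j_i,u_i,u_i')\odot\hat F^1. \tag{3.1}$$

Suppose first that a satisfying assignment exists, and let $F_0$ be its multilinear extension. Define $F_i$ by substituting $z_i$ for $\mathsf x_i$ in $F_{i-1}$. Player $j$ chooses $g=F_0(j)$, $v=F_0(u)$ and $v'=F_0(u')$. In step $i$, the player writes $F_{i-1}=F^0+\mathsf x_iF^1$ and chooses $\Delta_i=\hat F^1(j)$. Each choice uses only earlier coins, and (3.1) gives $w_i=\hat F_i(j)$. All players therefore output the constant $F_D$.

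Now consider a no-instance and arbitrary strategies. We regard the messages and the $w_i$ as functions of $j$. Given $e$, let $U$ be the set of players with $(v,v')\in P_e$. Let $C_i$ be the space of all $\hat F$ such that $F$ is multilinear and involves only $\mathsf x_{i+1},\dots,\mathsf x_D$. By the Schwartz–Zippel lemma, applied to the first coordinate, distinct elements of $C_i$ agree on at most a $D/q$ fraction of $J$. Set

$$\alpha_i=\max_{c\in C_i}\ \Pr_j[j\in U,\ w_i(j)=c(j)].$$

Then $\alpha_D$ is the largest fraction of players with a common output other than $\bot$.

Condition on the coins before $z_i$, and write $w_i=w^0+z_iw^1$, where

$$w^1=\Delta_i,\qquad w^0=w_{i-1}-(j_i,u_i,u_i')\odot\Delta_i .$$

Wherever $(w^0,w^1)$ agrees with a pair $(\hat F^0,\hat F^1)\in C_i^2$, equation (3.1) shows that $w_{i-1}$ agrees with the element of $C_{i-1}$ given by $F^0+\mathsf x_iF^1$. Lemma 9 thus applies with $\alpha=\alpha_{i-1}$, and gives

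$$\mathbb E_{z_i}\alpha_i\le\alpha_{i-1}+\eta+\frac4{\eta^4q}\le\alpha_{i-1}+2\eta .$$

It follows that $\mathbb E\,\alpha_D\le\mathbb E_e\,\alpha_0+\varepsilon/2$.

Let $\mathcal F$ be the set of multilinear polynomials that agree with $g$ on at least an $\varepsilon/4$ fraction of $J$. This set does not depend on $e$. If it had $l=\lceil8/\varepsilon\rceil$ members, inclusion–exclusion would give

$$1\ge l\varepsilon/4-l^2\eta^3/4>1 .$$

So $|\mathcal F|\le8/\varepsilon$. Whenever $\alpha_0\ge\varepsilon/4$, some $F\in\mathcal F$ has $(F(u),F(u'))\in P_e$. Each $F$ has this property for at most a $\delta$ fraction of constraints, since its values outside $\mathcal A$ can be replaced arbitrarily to obtain an assignment. Hence $\mathbb E_e\alpha_0\le\varepsilon/4+8\delta/\varepsilon=\varepsilon/2$, and the value is at most $\varepsilon$. ∎

### 3.2. Hardness of barycenters

In an ensemble, every member is tested by the same linear form $S(b)$. The players of a game, by contrast, have different and nonlinear output rules. We bridge this difference by asking each player to append a certificate for its output. Extra members, called *anchors*, provide a common origin against which the certificates are checked.

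**Theorem 11.** *There are constants $v_1,v_2\in(0,1)$ with the following property. Every language in NP reduces in quasi-polynomial time to ensembles of polylogarithmic depth such that, for $p=1,2$,*

$$V_p\ge v_p\ \text{ for yes-instances},\qquad V_p\le v_p-0.0014\ \text{ for no-instances}.$$

*Proof.* Take the game of Proposition 10 with $\varepsilon=1/16$. Write its circuits with AND and XOR gates and constants, and pad them to have the same number $W$ of wires, inputs included. Extend the tree by one round. The last message consists of a vector $\omega\in\mathbb F_2^W$ and a matrix $\Omega\in\mathbb F_2^{W\times W}$. The vector proposes values for the wires, and we write $c(\omega)$ for the part corresponding to the input $c$.

Let $a=(m,\omega,\Omega)$ be the full message sequence. Consider the following linear equations in $a$:

- the input wires for the messages equal $m$, and those for the player equal $j$;
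- every gate equation holds, with each product of two wires replaced by the corresponding entry of $\Omega$;
- the output wire equals 1.

They have the form $L_za=\ell_{j,z}$, where the linear map $L_z$ does not depend on $j$. Pad the systems to a common number of equations. Call player $j$ *valid at $z$* if $L_za=\ell_{j,z}$ and $\Omega=\omega\omega^{\mathsf T}$. In that case $\mathrm{out}(j,z,m)=c(\omega)$.

The ensemble has $2^{32}$ copies of each player, and $7|J|$ copies of an anchor for each $\alpha\in\mathbb F_2^{32}$. Thus players make up $1/8$ of its members. The last coin consists of three bits that select one of two kinds of test, together with uniform vectors $\lambda,\mu,\nu,\xi$ of the appropriate lengths, a vector $\theta\in\mathbb F_2^{32}$ and bits $\sigma,\tau$. The tests are as follows.

| Test | Probability | $S(b)\cdot a$ | $\phi$ for player $j$ | $\phi$ for anchor $\alpha$ |
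|---|---|---|---|---|
| check | $1/8$ | $\lambda\cdot L_za+\mu^{\mathsf T}\Omega\nu+\sigma\,\mu\cdot\omega+\tau\,\nu\cdot\omega$ | $\lambda\cdot\ell_{j,z}+\sigma\tau$ | $0$ |
| agreement | $7/8$ | $\xi\cdot c(\omega)$ | $0$ | $\alpha\cdot\theta$ |

The depth and the number of coin bits are polylogarithmic, so the ensemble can be written down in quasi-polynomial time. We use $\mathbb E_{\rm ch}$ and $\mathbb E_{\rm ag}$ for averages over the two kinds of leaves.

On a check, the exponent in the sign of player $j$ equals

$$\lambda\cdot(L_za+\ell_{j,z})+\mu^{\mathsf T}(\Omega+\omega\omega^{\mathsf T})\nu+(\sigma+\nu\cdot\omega)(\tau+\mu\cdot\omega).$$

For fixed $z$, the average of this sign is 0 if the linear system fails. Otherwise it is $2^{-1-\operatorname{rank}(\Omega+\omega\omega^{\mathsf T})}$. So the average is $1/2$ for a valid player and at most $1/4$ for any other player.

Write $\beta=\frac78\beta_A+\frac18\beta_P$, where $\beta_A$ and $\beta_P$ are the means over anchors and over players. On agreement tests, with all coins except $\theta$ fixed, we have $\beta_A=\mathbb E_\alpha\,t_\alpha(-1)^{\alpha\cdot\theta}$ for numbers $t_\alpha\in[-1,1]$ independent of $\theta$. Parseval's identity gives $\mathbb E_{\rm ag}\beta_A^2\le2^{-32}$. Since $|\cdot|^p$ is 2-Lipschitz on $[-1,1]$, the quantity $\mathbb E|\beta|^p$ is within $2^{-15}$ of

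$$F_p=\tfrac18\,\mathbb E_{\rm ch}\big|\tfrac78\beta_A+\tfrac18\beta_P\big|^p+\tfrac78\,\mathbb E_{\rm ag}\big|\tfrac18\beta_P\big|^p \tag{3.2}$$

for every registration.

For a yes-instance, let the anchors use the zero strategy. Let the players use strategies attaining value 1, followed by correct certificates. Then $\beta_A=1$ on checks, $\mathbb E_{\rm ch}\beta_P=1/2$, and $|\beta_P|=1$ on agreement tests. Therefore

$$F_1=\frac{29}{128},\qquad F_2\ge\frac{63}{512}.$$

For a no-instance, we bound the maximum of $F_p$. This functional is convex in $\beta_P$ and in the restriction of $\beta_A$ to checks, jointly. Choose one copy of each player at random, and let all copies of that player adopt its strategy. Likewise let all anchors adopt the strategy of one random anchor. This preserves both functions in expectation, because all anchors have the same data on checks. By Jensen's inequality, we may assume that each player uses one strategy and that all anchors share a strategy. Adding the anchors' strategy to every strategy leaves (3.2) unchanged. We may thus also assume that $\beta_A=1$ on checks.

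Let $\iota$ be the probability, over $j$ and $z$, that $j$ is not valid at $z$. The calculation for checks gives

$$\mathbb E_{\rm ch}\beta_P\le\tfrac12-\tfrac\iota4 .$$

Let $\varrho_c(z)$ be the fraction of players who are valid at $z$ and have output $c$. Their total contribution to $\beta_P$ on an agreement test is $\sum_c\varrho_c(z)(-1)^{\xi\cdot c}$. Its mean square is

$$\mathbb E_z\sum_c\varrho_c(z)^2\le\mathbb E_z\max_c\varrho_c(z)\le\tfrac1{16}.$$

Consequently,

$$\mathbb E_{\rm ag}\beta_P^2\le\mathbb E_{\rm ag}|\beta_P|\le\min\{1,\iota+\tfrac14\}=1-(\tfrac34-\iota)_+ .$$

Substituting into (3.2), and using $\beta_P^2\le1$ on checks, we obtain

$$F_1\le\frac{29}{128}-\frac{\iota}{256}-\frac7{64}\Big(\frac34-\iota\Big)_+,\qquad F_2\le\frac1{512}\Big(64-\frac72\iota-7\Big(\frac34-\iota\Big)_+\Big).$$

Considering $\iota\ge1/2$ and $\iota<1/2$ separately gives

$$F_1\le\frac{29}{128}-\frac1{512},\qquad F_2\le\frac{63}{512}-\frac3{2048}.$$

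Take $v_1=\frac{29}{128}-2^{-15}$ and $v_2=\frac{63}{512}-2^{-15}$. The theorem follows because $\frac3{2048}-2^{-14}>0.0014$. ∎

## 4. Applications to sequence alignment

In this section, we transfer the preceding results to strings. We begin with fixed scoring schemes and then treat schemes that are part of the input.

### 4.1. Fixed scoring schemes

Fix a scoring scheme with two letters $0$ and $1$, scaled so that $d(0,1)=1$. Let $d_-$ and $d_+$ be the least and greatest distances between distinct symbols in $\{0,1,-\}$.

**Proposition 12.** *Fix $0<\eta<1$. Given an ensemble of quasi-polynomial size and polylogarithmic depth, one can compute in quasi-polynomial time binary strings $x_1,\dots,x_M$ and an integer $n$ such that*

$$\Big|\frac{\mathrm{Med}}n-\frac{1-V_1}2\Big|\le\eta,\qquad\Big|\frac{\mathrm{SP}}n-\frac{1-V_2}2\Big|\le\eta .$$

*Proof.* Let $Q=\lceil16/(\eta d_-)\rceil$. Give the pairs $(b,l)\in\mathcal B\times\{1,\dots,2Q\}$ distinct binary codes $c_1\cdots c_\ell$ of a common length $\ell=O(\log(2Q|\mathcal B|))$. Define the *marker*

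$$w(b,l)=110\,c_10\,c_20\cdots c_\ell0 .$$

The *block* with leaf $b$ and *data letter* $x\in\{0,1\}$ is

$$w(b,1)\cdots w(b,Q)\ x\ w(b,Q+1)\cdots w(b,2Q).$$

All blocks have the same length $\Lambda>Q$. In a concatenation of blocks, the pattern $110$ occurs only at the start of a marker. Hence each marker occurs only in its designated places.

Form $T$ as in Section 2.3 with $R=\lceil4H\Lambda d_+/\eta\rceil$, and let $n=|T|$. The string $x_j$ has one block for each $t\in T$, in order. That block has leaf $b(t)$ and data letter

$$\phi_j(b(t))+S(b(t))\cdot\rho(t). \tag{4.1}$$

The total length is quasi-polynomial.

Note that among $M$ signs with mean $\beta$, the minority fraction is $(1-|\beta|)/2$. The fraction of ordered pairs that disagree is $(1-\beta^2)/2$.

*Upper bounds.* Given a registration, align the blocks $\pi_{a^j}(t)$ of the strings $x_j$ letter by letter, for each $t\in T^\circ$. Give each remaining letter its own column. This is possible by point 1 of Lemma 6. The aligned markers coincide, and the aligned data letters are

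$$\phi_j(b)+S(b)\cdot a^j(b)+S(b)\cdot\rho(t),\qquad b=b(t).$$

The last term is common to all rows. Each row has at most $\Lambda Hn/R$ remaining letters, and these contribute at most $2d_+\Lambda Hn/R\le\eta n$ to the cost of a pair. An optimal registration for $V_2$ therefore gives the upper bound on SP. For Med, use an optimal registration for $V_1$, and let $y$ consist of the aligned blocks with the majority data letter in each.

*Lower bounds.* The strings differ only in their data letters, so SP and Med are both at most $n$. For SP, take an optimal alignment. For Med, take an optimal $y$ and the merged alignment from Section 2.1. In either case the triangle inequality gives $\mathbb E_{i,j}d_A(i,j)\le2n$. Fix a reference row $*$ with $\mathbb E_jd_A(*,j)\le2n$.

Let $I_t$ be the interval of columns spanned by block $t$ of $x_*$. These intervals are disjoint. An *error* of row $j$ is a column in which rows $*$ and $j$ differ. Say that $j$ is *locked at $t$* if it has fewer than $Q/2$ errors in $I_t$. On average over $j$, the number of $t$ at which $j$ is not locked is at most

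$$\frac{4n}{d_-Q}\le\frac{\eta n}4 .$$

Suppose that $j$ is locked at $t$. Call $l$ *clean* if $j$ has no error in the columns spanned by the $l$th marker of block $t$ of $x_*$. More than half of the indices $l\le Q$ are clean, and so are more than half of the indices $l>Q$. A clean marker is aligned with an occurrence of the same word in $x_j$. That occurrence is the $l$th marker of a block with leaf $b(t)$.

All clean indices give the same block of $x_j$. Otherwise, the numbers of letters of $x_*$ and $x_j$ between the starts of two clean markers would differ by a nonzero multiple of $\Lambda$, requiring at least $\Lambda$ errors. Denote this block by $\pi_j(t)$. Then $\pi_j$ is an increasing partial map on $T$, and $b(\pi_j(t))=b(t)$.

We claim that if $j$ and $j'$ are both locked at $t$, and their blocks $\pi_j(t)$ and $\pi_{j'}(t)$ have different data letters, then

$$\text{rows } j \text{ and } j' \text{ have cost at least 1 within } I_t. \tag{4.2}$$

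There are indices $l\le Q<l'$ that are clean for both rows. In the columns from the start of marker $l$ to the end of marker $l'$, the two rows spell strings that differ only in the data letter. They also have equally many gaps there. The sums of the 1-Lipschitz function $d(\cdot,0)$ along these two row segments therefore differ by exactly 1. This proves (4.2).

Apply point 2 of Lemma 6 to each $\pi_j$, obtaining strategies $a^{j,r}$. Call $j$ *good at $t$* if it is locked at $t$ and $t$ is not exceptional for $\pi_j$. Let $\zeta_t$ be the fraction of rows that are not good at $t$. Then

$$\sum_t\zeta_t\le\frac{\eta n}4+\frac{Hn}R\le\frac{\eta n}2 .$$

By (4.1), a row that is good at $t=(r,b)$ has data letter $\phi_j(b)+S(b)\cdot a^{j,r}(b)$ in its block $\pi_j(t)$. Let $\beta^r$ be the mean of the registration $(a^{j,r})_j$.

By (4.2), the average cost of a pair of rows within $I_t$ is at least

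$$\frac{1-\beta^r(b)^2}2-2\zeta_t .$$

For the median, we can form at least $M\big((1-|\beta^r(b)|)/2-\zeta_t\big)$ disjoint pairs of good rows with different data letters. By (4.2) and the triangle inequality, each such pair has total cost at least 1 against $y$ within $I_t$.

Finally, $\mathbb E_b|\beta^r(b)|^p\le V_p$ for every $r$. Summing over $t$ gives both lower bounds. ∎

**Theorem 13.** *Fix any metric scoring scheme on an alphabet with at least two letters. It is quasi-NP-hard to approximate the sum-of-pairs alignment cost within a factor of $1.001$, and the same holds for the median string cost. In particular, unless NP has quasi-polynomial-time algorithms, neither problem has a polynomial-time or quasi-polynomial-time approximation scheme, even for binary strings with unit costs.*

*Proof.* Combine Theorem 11 with Proposition 12, taking $\eta=10^{-5}$. Use $p=1$ for Med and $p=2$ for SP. The optimum divided by $n$ is at most $(1-v_p)/2+\eta$ for a yes-instance. It is at least $(1-v_p)/2+0.0007-\eta$ for a no-instance. The ratio of these numbers exceeds $1.001$. ∎

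### 4.2. The factor two

If the scoring scheme is part of the input, it can evaluate the output rule of a game directly. No certificates are needed, and we obtain the optimal threshold.

**Theorem 14.** *For every $\varepsilon_0>0$, it is quasi-NP-hard to approximate either the sum-of-pairs alignment cost or the median string cost within a factor of $2-\varepsilon_0$ when the scoring scheme is part of the input. This holds even if all nonzero distances belong to $\{1,2\}$.*

*Proof.* Take the game of Proposition 10 with a small constant $\varepsilon$, and regard messages as elements of the field $\mathbb K=\mathbb F_{2^k}$. For $\kappa\in\mathbb K$, put

$$\mathbf v_\kappa=(1,\kappa,\kappa^2,\kappa^3),\qquad E_\kappa(m)=(m_1\mathbf v_\kappa,\dots,m_h\mathbf v_\kappa)\in(\mathbb K^4)^h .$$

Any four distinct vectors $\mathbf v_\kappa$ are linearly independent. Let $\mathcal B$ be the tree with the same coins as the game and with $4k$ bits in each round, so that $\mathbb F_2^H=(\mathbb K^4)^h$. We identify its leaves with those of the game. Form $T$ with $R=\lceil H/\varepsilon\rceil$, and let $n=|T|$.

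There is one string for each pair $(j,\kappa)\in J\times\mathbb K$, and we call $\kappa$ its *class*. Thus $M=2^k|J|\ge1/\varepsilon$. The letter of this string at position $t\in T$ is the tuple $(j,\kappa,\rho(t),b(t))$.

A *center* is a triple $(\sigma,b,c)\in\mathbb F_2^H\times\mathcal B\times\mathbb K$. A letter $(j,\kappa,\rho,b)$ *fits* this center if

$$\rho=\sigma+E_\kappa(m)\quad\text{for some } m \text{ with }\mathrm{out}(j,b,m)=c .$$

Two letters are *linked* if they fit a common center. We use one scoring scheme for each objective.

- For SP, the alphabet consists of the letters above, and distinct linked letters are at distance 1.
- For Med, the alphabet also contains the centers, and each letter is at distance 1 from the centers that it fits.

All other pairs of distinct symbols, including pairs with the gap, are at distance 2. Both schemes are metrics, and both can be computed in quasi-polynomial time by enumeration.

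*Yes-instances.* Choose strategies $m^j$ with common output $c(b)$. Apply point 1 of Lemma 6 to the strategy $E_\kappa(m^j)$ for each string. For $t\in T^\circ$, all the letters aligned at $t$ fit the center $(\rho(t),b(t),c(b(t)))$. Each string has at most $\varepsilon n$ other letters. Using the string of these centers as the consensus for Med, we obtain

$$\mathrm{SP},\ \mathrm{Med}\le(1+4\varepsilon)n. \tag{4.3}$$

*No-instances.* Consider any alignment of the $M$ strings. Each column defines a graph on the rows, with loops allowed, in which two rows are adjacent if they carry linked letters. Let $e$ be the probability that two independent random rows are adjacent in that column. We will show that

$$\mathcal L:=\sum_{\text{columns}}e\le(9\varepsilon)^{1/4}n. \tag{4.4}$$

For a given column, let $o$ be the fraction of rows that carry a letter. Let $t_4$ be the probability that four independent random rows form a closed walk in the order drawn. Two applications of Cauchy–Schwarz on the occupied rows give $e\le o\,t_4^{1/4}$. Since $o\le1$ and $\sum o=n$, Hölder's inequality gives

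$$\mathcal L\le n^{3/4}\Big(\sum t_4\Big)^{1/4}.$$

It suffices to prove that $\sum t_4\le9\varepsilon n$.

Write the four rows in cyclic order as $*,i,i'',i'$, and fix $*$. For each row $i$, let $\pi_i$ send a position of row $*$ to the position of row $i$ in the same column, when there is one. Point 2 of Lemma 6 supplies strategies $a^{i,r}$ for $\pi_i$.

If $\kappa_i\ne\kappa_*$, choose a $\mathbb K$-linear functional on $\mathbb K^4$ that sends $\mathbf v_{\kappa_i}$ to 1 and $\mathbf v_{\kappa_*}$ to 0. Apply it, round by round, to $a^{i,r}(b)+\rho(r,b)$. Since $\rho(r,b)$ does not depend on $b$, the result is a strategy $m^{i,r}$ for the game. If $\kappa_i=\kappa_*$, let $m^{i,r}=0$.

Suppose that the four rows have distinct classes and form a closed walk in the column containing position $t=(r,b)$ of row $*$. All four letters have leaf $b$. Write $\rho_u$ for the third component of the letter in row $u$. Each edge $uv$ of the walk gives message sequences $m_{u|v}$ and $m_{v|u}$ such that

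$$\rho_u+\rho_v=E_{\kappa_u}(m_{u|v})+E_{\kappa_v}(m_{v|u}),\qquad \mathrm{out}(j_u,b,m_{u|v})=\mathrm{out}(j_v,b,m_{v|u})\ne\bot .$$

Add the first identity over the four edges. The left sides cancel, so the independence of the four vectors $\mathbf v_\kappa$ gives $m_{*|i}=m_{*|i'}$. Hence the sequences $m_{i|*}$ and $m_{i'|*}$ give the players of rows $i$ and $i'$ the same output. If $t$ is exceptional for neither $\pi_i$ nor $\pi_{i'}$, these two sequences are exactly $m^{i,r}(b)$ and $m^{i',r}(b)$.

For fixed $*$ and $r$, the probability over $b,i,i'$ that these strategies give the same output other than $\bot$ is at most

$$\mathbb E_b\max_{c\ne\bot}\Pr_{i}\big[\mathrm{out}(j_i,b,m^{i,r}(b))=c\big]\le\varepsilon .$$

Here we have applied the bound on the value of the game to each class separately. Four random classes fail to be distinct with probability at most $6/2^k$. Row $*$ occupies $n$ columns, so

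$$\sum t_4\le n\Big(\varepsilon+\frac6{2^k}+\frac{2H}R\Big)\le9\varepsilon n .$$

This proves (4.4).

For SP, different strings have no letters in common. In a pair of distinct rows, each letter of the first row costs 2, except that it costs 1 when it faces a linked letter. Thus

$$\mathrm{SP}\ge2n(1-1/M)-(9\varepsilon)^{1/4}n .$$

For Med, a string $y$ longer than $2n$ is at distance more than $2n$ from every input. Suppose then that $|y|\le2n$, and take the merged alignment. In a column where $y$ has a center, let $\chi$ be the fraction of rows that fit it. Then $\chi^2\le e$, so Cauchy–Schwarz gives $\sum\chi\le\sqrt{2n\mathcal L}$. Any other letter of $y$ equals the letter of at most one row, and is at distance 2 from all the others. Therefore

$$\mathrm{Med}\ge2n-\sqrt2\,(9\varepsilon)^{1/8}n-4n/M .$$

Since $M\ge1/\varepsilon$, the ratio of either lower bound to the bound in (4.3) tends to 2 as $\varepsilon\to0$. ∎

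**Remark 15.** Theorem 14 matches the ratio of the center-star algorithm [12]. It also holds for the *center string* problem, which minimizes $\max_j\mathrm{ED}(x_j,y)$. In a yes-instance every string is within $(1+4\varepsilon)n$ of the consensus constructed above, and the maximum distance is always at least the average distance.

## 5. Conclusion and Future Work

We have shown that joint registration in tree quotients leads to an optimization problem that can verify NP statements, and that this problem already occurs among binary strings. Under the assumption that NP has no quasi-polynomial-time algorithms, this rules out approximation schemes for sum-of-pairs alignment and median strings. It also identifies 2 as the optimal ratio for general metric costs.

Two questions remain. The first is whether the assumption can be weakened to $\mathrm P\ne\mathrm{NP}$. Our simulation multiplies the length of the strings by $R^2$ at each level of the tree, so a polynomial-time reduction seems to require a further idea. The second is the best ratio for unit costs, which our results place between $1.001$ and $2$. We have not tried to optimize the lower constant.
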